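\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\alph*)},leftmargin=8mm}

\def\C{\mathbb{C}}\def\Z{\mathbb{Z}}\def\R{\mathbb{R}}
\def\O{\mathcal{O}}\def\K{\mathcal{K}}
\def\cR{\mathcal{R}}\def\cN{\mathcal{N}}\def\cQ{\mathcal{Q}}
\def\cV{\mathcal{V}}\def\cY{\mathcal{Y}}
\def\sP{\mathscr{P}}\def\sF{\mathscr{F}}
\def\KP{\mathcal{KP}}\def\Pc{\mathsf{P}}\def\h{\mathfrak{h}}
\def\Gr{\mathrm{Gr}}\def\la{\langle}\def\ra{\rangle}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\ch}{ch}
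\DeclareMathOperator{\wt}{wt}\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\im}{im}

\begin{document}

\title{Canonical bases and purity for Coulomb branches}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the classes of simple Koszul-perverse sheaves by bar invariance and a triangularity condition at $q=0$. The result holds for every quiver gauge theory and, more generally, for a gauge group of type $A$ with arbitrary matter of cotangent type. This answers a question of Cautis and Vasserot. We also show that these classes are almost orthonormal for the Schur index, and that every Koszul-perverse sheaf has a weight filtration with semisimple layers. The proof uses the Hodge theory of central sheaves in place of quiver Hecke algebras.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $G$ be a connected complex reductive group and $N$ a finite dimensional representation. Braverman, Finkelberg and Nakajima \cite{BFN} attach to this pair an algebra $A_{G,N}$, the quantized K-theoretic Coulomb branch. By Cautis and Williams \cite{CW2}, it is the Grothendieck ring of the category $\KP$ of Koszul-perverse sheaves. The simple objects $\sP_{\lambda,\mu}$ of $\KP$ give a basis with positive structure constants.

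This paper determines that basis when $G$ has type $A$, meaning that each simple factor of its Lie algebra is some $\mathfrak{sl}_n$. This covers all quiver gauge theories, with any loops, multiple edges, framing and dimension vector.

\begin{Theorem}[cf. \S\ref{sec:basis}]\label{thm:main}
Let $G$ have type $A$ and let $N$ be arbitrary. Then $b=[\sP_{\lambda,\mu}]$ is the unique element of $A_{G,N}$ such that
\begin{equation}\label{eq:main}
\overline b=b,\qquad f_\nu(b)\equiv\delta_{\lambda\nu}\,s_\mu \pmod q\quad\text{for every dominant coweight $\nu$.}
\end{equation}
\end{Theorem}

The terms in \eqref{eq:main} are as follows. The coweight $\lambda$ is dominant, $G_\lambda\subset G$ is its centralizer, and $s_\mu$ is the irreducible character of $G_\lambda$ with highest weight $\mu$. The ground ring is $\Z[q^{\pm1},u^{\pm1}]$, where $q$ is the loop shift and $u$ the Koszul shift. Abelianization embeds $A_{G,N}$ in the algebra of difference operators with rational coefficients on a maximal torus $T$, in which $D^\nu e^\chi=q^{2\la\chi,\nu\ra}e^\chi D^\nu$. Put
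\begin{equation}\label{eq:r}
r_\nu=\prod_{\chi}\prod_{j=0}^{\la\chi,\nu\ra-1}\bigl(1+uq^{2j+1-\la\chi,\nu\ra}e^\chi\bigr)\cdot
\prod_{\alpha}\prod_{j=0}^{\la\alpha,\nu\ra-1}\frac{(-q)^{1/2}}{1-q^{\la\alpha,\nu\ra-2j}e^{-\alpha}},
\end{equation}
where $\chi$ runs over the weights of $N^*$, with multiplicity, and $\alpha$ over all roots. The rational functions $f_\nu(a)$ of a difference operator $a$ are defined by
\begin{equation}\label{eq:f}
a=\sum_\nu D^{\nu/2}\,f_\nu(a)\,r_\nu\,D^{\nu/2}.
\end{equation}
The bar involution replaces $q$ by $q^{-1}$ in each $f_\nu(a)$. It is an anti-automorphism. A congruence modulo $q$ means that the expansion of the difference at $q=0$ contains only positive powers of $q$.

The conditions \eqref{eq:main} can be solved by a finite recursion (Remark \ref{rem:algorithm}). They also have a categorical counterpart. We say that the simple object $q^ku^j\sP_{\lambda,\mu}$ has \emph{weight} $k$.

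\begin{Theorem}[cf. \S\ref{sec:mixed}]\label{thm:mixed}
Let $G$ have type $A$ and let $N$ be arbitrary. If $\sP,\sP'\in\KP$ are simple and $\Ext^1(\sP,\sP')\ne0$, then $\wt\sP'>\wt\sP$. Hence every object of $\KP$ has a finite functorial decreasing filtration whose $k$th layer is a direct sum of simples of weight $k$.
\end{Theorem}

\subsection{Outline of the proof}

Each simple object of $\KP$ is built from a simple perverse coherent sheaf $P$ on the affine Grassmannian. We first show that its class is $\sum_ku^k[I^k(P)]$, where $I^k(P)$ is the image of an explicit endomorphism of $\Lambda^k\cQ\otimes P$. Here $\cQ$ is the quotient of two lattices in $N^*(\!(t)\!)$, and the endomorphism is a monomial in the operators $t_1,\dots,t_k$ on $\cQ^{\otimes k}$. The image is taken in a category which is not semisimple, so its class is not visible in K-theory.

The central result is Theorem \ref{thm:lefschetz}. It says that the multiplicity spaces of $\cQ^{\otimes k}\otimes P$ satisfy hard Lefschetz and the Hodge--Riemann relations for all positive combinations of $t_1,\dots,t_k$. Hard Lefschetz gives bar invariance. The purity theorem of Cattani--Kaplan--Schmid and Kashiwara--Kawai \cite{CKS,KK} gives the congruence in \eqref{eq:main} and Theorem \ref{thm:mixed}.

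There are two steps in the proof of Theorem \ref{thm:lefschetz}. For the standard representation of $GL_n$ we pass to a nilpotent cone. There the $t_a$ become the monodromy operators of a convolution of central sheaves, and we polarize them using a degenerating family of projective varieties. To reach other representations we must tensor lattices over $\C[\![t]\!]$, which amounts to setting $t_1=t_2$. We prove that this operation preserves polarizability (Proposition \ref{prop:diagonal}).

\subsection{The Schur index and related work}

The Schur index defines a pairing on $A_{G,N}$, given by formula \eqref{eq:schur} below. Theorem \ref{thm:main} yields a second characterization of the basis, parallel to that of Lusztig and Kashiwara.

\begin{Corollary}[cf. \S\ref{sec:schur}]\label{cor:schur}
Let $G$ have type $A$. The classes $[\sP_{\lambda,\mu}]$ are orthonormal modulo $q$. The elements $\pm u^j[\sP_{\lambda,\mu}]$ are the only $b\in A_{G,N}$ with $\overline b=b$ and $(b,b)\equiv1\pmod q$.
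\end{Corollary}

Statements of this shape were predicted by Gaiotto \cite{Ga}. He conjectures that Coulomb branch algebras have bar invariant bases which are orthonormal modulo $q$, and suggests that this reflects a triangularity property of simple objects. We do not discuss his remaining axioms.

For $G=GL_n$ and $N=0$, Finkelberg and Fujita \cite{FF} identified the simples with a dual canonical basis of type $A_1^{(1)}$, using the bar involution of \cite{CW1}. See also \cite{SVV}, and \cite{DK} for canonical bases coming from noncommutative resolutions of affine Schubert varieties. Our passage to the nilpotent cone is taken from \cite{FF}, where the idea is credited to Bezrukavnikov. The case $N=0$ of Theorem \ref{thm:main} is in essence a reformulation of \cite{B1,FF}.

Cautis and Vasserot \cite{CV} treated unframed simply laced quivers of finite type with strictly dominant dimension vector, by means of a functor from affine quiver Hecke modules. No such functor is known for general quivers. They ask in \cite[\S1.2]{CV} whether the simples can nevertheless be characterized in the manner of a dual canonical basis. Theorem \ref{thm:main} answers this for all quivers. Our proof does not use their functor.

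We do not settle groups outside type $A$. The hypothesis on $G$ is used only to prove Proposition \ref{prop:pure} and Theorem \ref{thm:lefschetz}, which concern the affine Grassmannian alone.

\subsection{Structure of paper}
\begin{itemize}[leftmargin=8mm]
\item \S\ref{sec:coulomb} fixes conventions and interprets $f_\nu$ through transversal slices.
\item \S\ref{sec:simples} describes the simples of $\KP$ in terms of the images $I^k(P)$.
\item \S\ref{sec:cone} constructs weights and polarizations on the nilpotent cone.
\item \S\ref{sec:gr} transfers them to the affine Grassmannian and to arbitrary representations.
\item \S\ref{sec:proofs} proves the results stated above.
\item Appendix \ref{app} contains the linear algebra.
\end{itemize}

\section{Coulomb categories}\label{sec:coulomb}

In this section and the next, $G$ may have any type.

\subsection{Conventions}

Let $\O=\C[\![t]\!]$, $\K=\C(\!(t)\!)$ and $\Gr=G_\K/G_\O$. The orbit of $t^\nu$ is $\Gr_\nu$, and $d_\nu$ is its dimension. The loop $\C^\times$ acts on $t^j\mathfrak g\subset\operatorname{Lie}G_\K$ with weight $2j$. For a representation $E$ of $G$, it acts on $t^jE\subset E_\K$ with weight $2j+1$. The residue pairing between $E_\K$ and $E^*_\K$ is then invariant. The scaling $\C^\times$ acts on $N$ with weight one. Any other choice of loop weight on $N$ amounts to reparametrizing $\C^\times\times\C^\times$.

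We write $qF$ for the twist of $F$ by the loop character of weight one. We write $uF$ for the twist of $F[1]$ by the scaling character of weight $-1$. In \cite{CV} these are $F\{-1\}$ and $F[1]\la-1\ra$. On components of $\Gr$ where $d_\nu$ is odd, cohomological degrees and loop weights are formally taken in $\frac12+\Z$, and $[\frac12]$ contributes a fixed $\sqrt{-1}$ to characters. We use the untwisted convolution product, and abbreviate $\Lambda_v(V)=\sum_kv^k\ch\Lambda^kV$.

\subsection{Slices and weights}\label{sec:slices}

The cocharacter $\gamma_\nu(a)=(\nu(a)^{-1},a)$ of $G_\O\rtimes\C^\times$ fixes $t^\nu$. By \emph{degree at $t^\nu$} we mean weight under $\gamma_\nu$. Characters at $t^\nu$ are taken with respect to $G_\nu\times\gamma_\nu(\C^\times)$, with $q$ recording the degree. An affine root vector $t^je_\alpha$ has degree $2j-\la\alpha,\nu\ra$. This has two consequences.
\begin{itemize}[leftmargin=8mm]
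\item The stabilizer of $t^\nu$ has reductive part $G_\nu\times\gamma_\nu(\C^\times)$, and the Lie algebra of its unipotent radical has positive degrees.
\item Let $W_\nu$ be the orbit of $t^\nu$ under $\ker(G[t^{-1}]\to G)$, and let $X\subset\Gr$ be a closed invariant subscheme of finite type containing $t^\nu$. Then $W_\nu\cap X$ is affine and its coordinate ring is generated in positive degrees.
\end{itemize}
Recall that $W_\nu\cap X$ is a transversal slice to $\Gr_\nu$ in $X$. For an equivariant coherent complex $F$ on $X$ put
\[
f^0_\nu(F)=(-q)^{-d_\nu/2}\ch R\Gamma(W_\nu,F|_{W_\nu})\in R(G_\nu)(\!(q)\!).
\]
This is the expansion of a rational function. Let $F_{t^\nu}$ be the derived fiber, computed in $X$. A minimal graded free resolution on the slice shows that $F_{t^\nu}$ and $R\Gamma(W_\nu,F|_{W_\nu})$ have the same lowest degree, and that
\begin{equation}\label{eq:fiber}
\ch R\Gamma(W_\nu,F|_{W_\nu})=\ch F_{t^\nu}\cdot\ch\C[W_\nu\cap X].
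\end{equation}

Let $\Pc_X$ be the category of $G_\O\rtimes\C^\times$-equivariant perverse coherent sheaves on $X$ \cite{ArB}. Tensoring with an equivariant vector bundle is an exact functor on $\Pc_X$. Let $\cV$ be the bundle on $\Gr_\lambda$ whose fiber at $t^\lambda$ has character $q^{d_\lambda/2}s_\mu$, and let $P_{\lambda,\mu}$ be the intermediate extension of $\cV[d_\lambda/2]$. It is pushed forward from the reduced closure of $\Gr_\lambda$. The simple objects are the $q^kP_{\lambda,\mu}$, and we set $\wt(q^kP_{\lambda,\mu})=k$. For dominant $\nu$ we have
\begin{equation}\label{eq:triangular}
f^0_\lambda(P_{\lambda,\mu})=s_\mu,\qquad f^0_\nu(P_{\lambda,\mu})=0\ \text{ unless }\nu\le\lambda.
\end{equation}

\subsection{Koszul-perverse sheaves}\label{sec:KP}

The space $\cR\to\Gr$ is the derived intersection of the two families of lattices $N_\O$ and $gN_\O$ in $N_\K$. Let $i$ be its embedding in the second family, and $\sigma$ the zero section of that family. For a coherent complex $\sF$ on $\cR$, equivariant under $(G_\O\rtimes\C^\times)\times\C^\times$, decompose by scaling weight:
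\[
\kappa(\sF)=\sigma^*i_*\sF=\bigoplus_ku^k\kappa_k(\sF).
\]
For $X$ as above and $M\gg0$, let $Y$ be the derived kernel of the map of vector bundles on $X$
\begin{equation}\label{eq:Y}
gN_\O/t^MN_\O\longrightarrow t^{-M}gN_\O/N_\O.
\end{equation}
These spaces are cofinal among the finite dimensional approximations of $\cR$, and $\kappa$ is defined on them in the same way. We use the following results of \cite[\S\S2--3]{CW2}.
\begin{itemize}[leftmargin=8mm]
\item Every coherent complex on $\cR$, and every morphism, comes from some $Y$ by flat pullback and closed pushforward. These functors commute with $\kappa$.
\item On $\cR$ and on each $Y$ the functor $\kappa$ is conservative. There is a t-structure for which all the $\kappa_k$ are t-exact with respect to the perverse t-structure. Its heart on $\cR$ is $\KP$, a monoidal category of finite length.
\item The simples of $\KP$ are the $q^ku^j\sP_{\lambda,\mu}$. Here $\sP_{\lambda,\mu}$ is supported over $\overline{\Gr}_\lambda$, and over $\Gr_\lambda$ it is the pullback of $P_{\lambda,\mu}$ to the classical vector bundle $N_\O\cap gN_\O$.
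\end{itemize}

\subsection{Abelianization and the bar involution}

The functor $\kappa$ induces an injective algebra homomorphism $A_{G,N}\to A_{G,0}[u^{\pm1}]$. Localization to torus fixed points embeds the target in the algebra of difference operators, sending the skyscraper at $t^\nu$ to $D^\nu$. See \cite[\S5]{BFN} and \cite[\S8]{FT}.

Splitting $D^\nu$ into two halves in \eqref{eq:f} converts loop weights into degrees at $t^\nu$. The second product in \eqref{eq:r} is $(-q)^{d_\nu/2}/\Lambda_{-1}(T^*_{t^\nu}\Gr_\nu)$. The first is $\Lambda_u(S_\nu)$, where
\[
S_\nu=N^*_\O/(N^*_\O\cap t^\nu N^*_\O).
\]
Since $\Gr$ is locally the product of $\Gr_\nu$ and $W_\nu$, we obtain
\begin{equation}\label{eq:fN}
f_\nu(a)=f^0_\nu(\kappa(a))\big/\Lambda_u(S_\nu),\qquad a\in A_{G,N}.
\end{equation}

\begin{Lemma}\label{lem:bar}\hfill
\begin{enumerate}
\item For $a\in A_{G,N}$ we have $f_\nu(a)\in R(G_\nu)(\!(q)\!)[u^{\pm1}]$.
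\item The bar involution is an anti-automorphism of the algebra of difference operators.
\end{enumerate}
\end{Lemma}

\begin{proof}
The classical locus of $\cR$ is a vector bundle over each Iwahori orbit. So, after inverting the nonzero elements of $R(T)[q^{\pm1}]$, its torus equivariant K-group is spanned by the structure sheaves of the classical fibers over the points $t^\nu$. The map $\kappa$ sends such a class to $\Lambda_u(S_\nu)$ times a skyscraper. Thus \eqref{eq:fN} is a Laurent polynomial in $u$. Expanding the denominator in powers of $u$ shows that its coefficients lie in $R(G_\nu)(\!(q)\!)$. This proves (a).

Let $\tau$ be the anti-automorphism which inverts $q^{1/2}$ and fixes $u$, $e^\chi$ and $D^\nu$. Let $\Delta(y)$ be the Weyl denominator, for $y\in T$. The first product in \eqref{eq:r} is fixed by $\tau$. For the second, the ratio telescopes:
\[
\frac{\tau(r_\nu)}{r_\nu}=\prod_{\la\alpha,\nu\ra>0}q^{-\la\alpha,\nu\ra}\,
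\frac{1-q^{\la\alpha,\nu\ra}e^{-\alpha}}{1-q^{-\la\alpha,\nu\ra}e^{-\alpha}}
=\frac{\Delta(q^{-\nu}y)}{\Delta(q^{\nu}y)}.
\]
Hence $\overline a=\Delta^{-1}\tau(a)\Delta$, which proves (b).
\end{proof}

\section{Simple objects as images}\label{sec:simples}

The goal of this section is to compute $\kappa$ on simple objects. The answer is the one suggested by the description of $\KP$ through Clifford algebras announced in \cite[\S1]{CW2}. We give a direct proof.

\subsection{The bundles $\cQ^M_E$}

Let $E$ be a representation of $G$. Over $X$ we have the lattices $L_0=E_\O$ and $L=gE_\O$. Call an integer $M$ \emph{admissible} if $t^ML\subset L_0$. In that case
\[
\cQ^M_E=L_0/t^ML
\]
is an equivariant vector bundle with an endomorphism $t$ of degree two. A weight vector $e_\chi\in E$ contributes to its fiber at $t^\nu$ the vectors
\begin{equation}\label{eq:Qfiber}
t^je_\chi\quad\text{of degree}\quad 2j+1-\la\chi,\nu\ra,\qquad 0\le j<M+\la\chi,\nu\ra.
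\end{equation}

Now take $M\gg0$ and $\cQ=\cQ^M_{N^*}$. The transpose of \eqref{eq:Y} is the natural map $L_0/t^ML\to t^{-M}L_0/L$, which we identify with $t^M:\cQ\to q^{-2M}\cQ$. For $P\in\Pc_X$ define
\[
I^k(P)=\im\bigl(\Lambda^k(t^M):\Lambda^k\cQ\otimes P\to q^{-2kM}\Lambda^k\cQ\otimes P\bigr)\in\Pc_X.
\]

\subsection{The object $\kappa(\sP_{\lambda,\mu})$}

Let $p:Y\to X$ be the projection and $s:X\to Y$ the zero section. The algebra $p_*\O_Y$ is the Koszul complex $\Sym(q^{-2M}\cQ\oplus\cQ[1])$, with differential $t^M$ and generators of scaling weight $-1$. Comparing it with the Koszul resolution of the zero section gives
\begin{equation}\label{eq:std}
\kappa_k(p^*P)=\Lambda^k\cQ\otimes P,\qquad \kappa_k(s_*P)=q^{-2kM}\Lambda^k\cQ\otimes P,
\end{equation}
and shows that the canonical map $p^*P\to s_*P$ induces $\Lambda^k(t^M)$. In particular $p^*P$ and $s_*P$ are Koszul-perverse.

Suppose that $\sF$ is a complex on $Y$ with $\kappa_k(\sF)=0$ for $k<0$. By the graded Nakayama lemma, $p_*\sF$ and $s^*\sF$ have no positive scaling weights, and both have weight zero part $\kappa_0(\sF)$. Adjunction gives
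\begin{equation}\label{eq:adj}
\Hom(p^*P,\sF)=\Hom(P,\kappa_0\sF),\qquad \Hom(\sF,s_*P)=\Hom(\kappa_0\sF,P).
\end{equation}

\begin{Proposition}\label{prop:image}
Up to a power of $u$, every simple Koszul-perverse sheaf on $Y$ is the image of $p^*P\to s_*P$ for a simple $P\in\Pc_X$. For $M\gg0$ we have
\[
\kappa(\sP_{\lambda,\mu})\cong\bigoplus_{k\ge0}u^kI^k(P_{\lambda,\mu}).
\]
\end{Proposition}

\begin{proof}
Let $\sF$ be simple, shifted so that $P=\kappa_0(\sF)\neq0$ and $\kappa_k(\sF)=0$ for $k<0$. By \eqref{eq:adj}, a nonzero subobject $P'\subset P$ gives a nonzero map $p^*P'\to\sF$. This map is surjective, so $P'=P$. Hence $P$ is simple. The identity of $P$ gives a surjection $p^*P\to\sF$ and an injection $\sF\to s_*P$, and their composition is the canonical map. This proves the first claim. By \eqref{eq:std} and exactness, $\kappa_k(\sF)=I^k(P)$.

The functor from $Y$ to $\cR$ is t-exact and conservative, so $\sP_{\lambda,\mu}$ comes from a simple object on some $Y$. Therefore $\kappa(\sP_{\lambda,\mu})=u^a\bigoplus_ku^kI^k(P)$ for some $a$ and some simple $P$. The support of this complex is that of $P$. Restricting to $\Gr_\lambda$ gives $a=0$ and $P=P_{\lambda,\mu}$.
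\end{proof}

\section{The nilpotent cone}\label{sec:cone}

In this section $H$ is a product of general linear groups and $\cN\subset\h$ is its nilpotent cone. We use the polarizable modules and the multiplicity spaces $\Phi_S$ of Appendix \ref{app}.

\subsection{Duality}

Let $\C^\times$ act so that linear functions on $\h$ have degree two. Let $\Pc_\cN$ be the category of $H\times\C^\times$-equivariant perverse coherent sheaves on $\cN$. For a representation $V$ of $H$ and $P\in\Pc_\cN$, the object $V\otimes P$ has a tautological nilpotent endomorphism $x$ of degree two.

Let $e\in\cN$ lie in an orbit $O_e$ of dimension $2a_e$. An $\mathfrak{sl}_2$-triple identifies the reductive part of its stabilizer with $H_e\times\C^\times$, where $H_e$ centralizes the triple. We measure degrees at $e$ by this $\C^\times$, so that $e$ raises degrees by two. The unipotent radical of the stabilizer has positive degrees, and so do the coordinates on the Slodowy slice. A simple object is the intermediate extension of $\cV_\rho[a_e]$, where $\cV_\rho$ is the bundle on $O_e$ given by an irreducible representation $\rho$ of $H_e\times\C^\times$. We define its weight to be $\deg\rho-a_e$.

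For a complex $F$ on $\cN$ let $\iota_e(F)\in R(H_e)[q^{\pm1}]$ be the character of its derived fiber at $e$, computed in $\h$. Since $\h$ is a vector space, $\iota_e(F)$ is the restriction of $\iota_0(F)\in R(H)[q^{\pm1}]$. This restriction commutes with $q\mapsto q^{-1}$, because $\mathfrak{sl}_2$-weights are symmetric. We denote that substitution by a bar.

\begin{Lemma}\label{lem:dual}
The map $\iota_0$ is injective on $K_0(\Pc_\cN)$. If $P$ is simple of weight zero, then $\overline{\iota_0(P)}=\varepsilon\,\iota_0(P)$, where $\varepsilon=(-q^{-2})^{\dim\h}$.
\end{Lemma}

\begin{proof}
Let $O_e$ be open in the support of $P$. The conormal space to $O_e$ is $q^2\h^e$, where $\h^e$ is the centralizer of $e$. So
\[
\iota_e(P)=(-q)^{a_e}\ch(\rho|_{H_e})\,\Lambda_{-1}(q^2\h^e).
\]
Injectivity follows by triangularity. Each graded piece of $\h^e$ is a self-dual $H_e$-module. If $k_1,\dots,k_c$ are the degrees of $\h^e$, then $c=\dim\h-2a_e$ and $\sum(k_i+1)=\dim\h$. The bar therefore multiplies $\Lambda_{-1}(q^2\h^e)$ by $(-1)^cq^{-\dim\h-c}$, and it multiplies $\iota_e(P)$ by $\varepsilon$.

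Let $P'$ be the pullback of $R\mathcal Hom_\h(P,\O_\h)$ under transposition on $\h$ and inverse transposition on $H$. It is a shift of a simple object with the same support, and $\iota_0(P')=\overline{\iota_0(P)}$. We have just seen that $\iota_e(P')=\varepsilon\,\iota_e(P)$. This identifies the simple object, so $[P']=\varepsilon[P]$.
\end{proof}

\subsection{Weights}

We recall the following results of Arkhipov and Bezrukavnikov \cite{AB}, \cite[Thms.~1, 2 and \S2.3]{B2}; see \cite{AR} for the reductive setting. Let $\mathrm{Fl}$ be the affine flag variety of the dual group of $H$ over $\overline{\mathbb F}_p$, and identify $\overline{\mathbb Q}_\ell$ with $\C$.
\begin{itemize}[leftmargin=8mm]
\item The category of $H$-equivariant perverse coherent sheaves on $\cN$ is equivalent to a Serre quotient of the category of Iwahori equivariant perverse sheaves on $\mathrm{Fl}$. Simple objects correspond to intersection complexes $\mathrm{IC}_w$, and the labelling does not depend on $p$.
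\item The functor $V\otimes-$ corresponds to convolution with Gaitsgory's central sheaf $Z(V)$ \cite{Gai}, and $x$ corresponds to the logarithm of its monodromy.
\item Dilation of $\cN$ corresponds to Frobenius (see also \cite[\S4]{B1}). This identification is constructed from the Weil structures on central and Wakimoto sheaves, so it respects the action of $Z(V)$.
\end{itemize}
We also use that $D^b(\Pc_\cN)$ is the bounded derived category of $H\times\C^\times$-equivariant coherent sheaves on $\cN$ \cite{A}. The next statement is a form of the positivity lemma of \cite{B1}. We include the proof to fix the normalization.

\begin{Proposition}\label{prop:weights}
Let $P\in\Pc_\cN$ be simple of weight zero.
\begin{enumerate}
\item If $P'$ is simple and $\Ext^1(P,P')\ne0$, then $\wt P'>0$.
\item Index the monodromy filtration of $x$ on $V\otimes P$ so that $x^k$ identifies layer $-k$ with layer $k$. Then layer $k$ is a direct sum of simples of weight $k$.
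\item If $O_e$ is not open in the support of $P$, then the derived fiber $P_e$, computed in $\cN$, lies in degrees $>a_e$.
\end{enumerate}
\end{Proposition}

\begin{proof}
An object of $\Pc_\cN$ gives an object of the Serre quotient with a Weil structure. A simple object $S$ gives a pure one. Let $\omega(S)$ be minus its Frobenius weight. Since $q^2$ corresponds to the Tate twist, $\omega(qS)=\omega(S)+1$.

We first check (a) and (b) with $\omega-\omega(P)$ in place of $\wt$. A nonsplit extension of two simples has a minimal lift to a Weil perverse sheaf, with the same simple head and simple socle. So (a) follows from the weight filtration and the semisimplicity of pure sheaves \cite[5.3.5, 5.3.8]{BBD}. The sheaf $Z(V)*\mathrm{IC}_w$ is obtained by nearby cycles from a pure perverse sheaf \cite{Gai}. So (b) is Gabber's theorem that its monodromy and weight filtrations agree \cite[5.1.2]{BB}.

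We now show that $\omega$ is constant on simples of weight zero. Let $S$ be such a simple, and suppose that $m(q)=\sum_k[V\otimes P:q^kS]\,q^k$ is nonzero. By Lemma \ref{lem:dual}, $m(q)$ is symmetric about degree $0$. By the symmetry of the monodromy filtration, it is symmetric about degree $\omega(P)-\omega(S)$. Hence $\omega(S)=\omega(P)$. Now take for $P$ the shift of $\O_\cN$ of weight zero. Then $\iota_0(P)$ is a nonzero element of $\Z[q^{\pm1}]$, and $\iota_0(P)[S]=\iota_0(S)[P]$ by injectivity of $\iota_0$. So every $S$ has $m(q)\ne0$ for some $V$. This proves (a) and (b).

For (c), let $\cN'$ be the complement in $\cN$ of $\overline O_e\smallsetminus O_e$. Its equivariant coherent derived category is the derived category of a Serre quotient of $\Pc_\cN$. By (a), objects of $\Pc_\cN$ have an exact functorial weight filtration with semisimple layers \cite[\S4.1]{BGS}, and this passes to the quotient. So for a simple $P'\not\cong P$ and any $j$,
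\begin{equation}\label{eq:open}
\Hom_{\cN'}(P,P'[j])\ne0\ \Longrightarrow\ \wt P'>0.
\end{equation}
The degrees of $P_e$ are bounded below, because the slice is positively graded. Its part of lowest degree is a quotient complex of representations of the stabilizer. Choose an irreducible constituent $\rho$ in the cohomology of this part. By adjunction we get a nonzero map on $\cN'$ from $P$ to a shift of $\cV_\rho$. Now \eqref{eq:open} gives $\deg\rho>a_e$.
\end{proof}

\subsection{Polarizations}

\begin{Proposition}\label{prop:polar}
Let $P,S\in\Pc_\cN$ be simple of weight zero. Let $V_1,\dots,V_m$ be standard representations of factors of $H$, with tautological endomorphisms $x_1,\dots,x_m$. Then $\Phi_S(V_1\otimes\dots\otimes V_m\otimes P)$ is polarizable with center $0$.
\end{Proposition}

\begin{proof}
Let $P$ and $S$ correspond to $\mathrm{IC}_w$ and $\mathrm{IC}_y$, and put $Q=Z(V_1)*\dots*Z(V_m)*\mathrm{IC}_w$. Let $\gr$ refer to the monodromy filtration of $x_1+\dots+x_m$. By Gabber's theorem $\gr Q$ is semisimple and each $x_a$ acts on it with degree two. By Proposition \ref{prop:weights} and Lemma \ref{lem:mult}, the module in question is $\Hom(\mathrm{IC}_y,\gr Q)$.

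The varieties involved are defined over $\Z$. Taking $p$ large, we may therefore work over $\C$ in the classical topology \cite[\S6.1]{BBD}. A common rescaling of the $x_a$ does not change the isomorphism class of a graded module. For simplicity of notation let $H=GL_d$; for a product one uses one chain of bundles for each factor.

Step 1: a family over $\mathbb A^m$. By a chain we mean an increasing sequence $(\cV_j)_{j\in\Z}$ of rank $d$ bundles on the $t$-line, each of colength one in the next, with $\cV_{j-d}=t\cV_j$. Let $\cV^0$ be the standard chain. Let $\cY\to\mathbb A^m$ be the projective family whose fiber over $(z_1,\dots,z_m)$ classifies
\begin{itemize}[leftmargin=8mm]
\item chains $\cV^0\supset\cV^1\supset\dots\supset\cV^m$, with each $\cV^{a-1}_j/\cV^a_j$ of length one and supported at $z_a$, and
\item a point of the Bott--Samelson variety of a reduced word for $w$, based at $\cV^m$.
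\end{itemize}
A single step $\cV^{a-1}\supset\cV^a$ is the Drinfeld local model. It is semistable over the $z_a$-line \cite[3.69]{RZ}, and its nearby cycles are $Z(V_a)$. Since chains are locally trivial, $\cY$ is locally a product of $m$ such models and a smooth variety. Thus, near the central fiber $\cY_0$, the $z_a$ are products of disjoint sets of local coordinates.

Let $\Psi$ be the complex of nearby cycles on $\cY_0$, formed with the universal cover of a product of $m$ punctured discs. By the K\"unneth formula it is, up to shift, the twisted product of the $Z(V_a)$ and a constant sheaf. Recording the last chain gives a map $\pi:\cY_0\to\mathrm{Fl}$. By the decomposition theorem for the Bott--Samelson map, a shift of $Q$ is a direct summand of $\pi_*\Psi$, compatibly with all $m$ monodromies.

Step 2: an exact functor. The Pl\"ucker coordinates of the last chain define a map from $\cY$ to a projective space $\mathbb P$. On $\cY_0$ it factors through an embedding of $B=\pi(\cY_0)$. Choose a general hypersurface $\Sigma\subset\mathbb P$ of large even degree. The double cover of $\mathbb P$ branched along $\Sigma$ gives a rank one local system $\mathcal L$ on the complement, with monodromy $-1$. Put
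\[
\Gamma(F)=H^*_c(B\smallsetminus\Sigma,F\otimes\mathcal L).
\]
Let $F$ be perverse and constructible for the Schubert cells. Since $\Sigma$ is transversal to the cells, the $!$- and $*$-extensions of $F\otimes\mathcal L$ across $\Sigma$ agree. Artin vanishing then shows that $\Gamma(F)$ lies in cohomological degree zero. So $\Gamma$ is exact on such sheaves. The Euler characteristic of $\Gamma(\mathrm{IC}_y)$ is a polynomial in $\deg\Sigma$ whose leading coefficient is the degree of the Schubert variety. So $\Gamma(\mathrm{IC}_y)\neq0$ whenever $\mathrm{IC}_y$ is supported on $B$. Since
\[
\gr\Gamma(Q)=\Gamma(\gr Q)=\bigoplus_{y'}\Hom(\mathrm{IC}_{y'},\gr Q)\otimes\Gamma(\mathrm{IC}_{y'}),
\]
it suffices to show that $\gr\Gamma(Q)$ is polarizable with center $0$.

Step 3: a variation of Hodge structure. Let $\widetilde\cY\to\cY$ be the pullback of the double cover. By Bertini's theorem the pullback of $\Sigma$ is transversal to the normal crossing strata of $\cY_0$. So $\widetilde\cY$ has the same local form as $\cY$ over a small polydisc, and its complex of nearby cycles is the pullback of $\Psi$. The fibers $\widetilde\cY_z$ with all $z_a\ne0$ are smooth and projective, and the monodromies are unipotent.

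By proper base change, the anti-invariant part of $H^*(\widetilde\cY_z,\C)$ is $\Gamma(\pi_*\Psi)$. It contains $\Gamma(Q)$ as a direct summand of $\C[x_1,\dots,x_m]$-modules. By Theorem \ref{thm:hodge}(a), $\gr H^*(\widetilde\cY_z,\C)$ is polarizable with center $0$. So is its direct summand $\gr\Gamma(Q)$.
\end{proof}

\section{The affine Grassmannian}\label{sec:gr}

From now on $G$ has type $A$.

\subsection{Comparison with the nilpotent cone}\label{sec:compare}

Write $G_{\mathrm{ad}}=\prod_iPGL_{n_i}$, with at least one factor and $n_i=1$ allowed. The group $G_1=G\times_{G_{\mathrm{ad}}}\prod_iGL_{n_i}$ is an extension of $G$ by a central torus. Each reduced component of $\Gr_G$ is the isomorphic image of one of $\Gr_{G_1}$. Pullback is exact, is injective on simples, and preserves weights, slices and the bundles $\cQ^M_E$. So in this section we may replace $G$ by $G_1$.

Then $G$ has standard representations $V_i$, and its derived group is $\prod_iSL_{n_i}$. Every irreducible representation is a summand of $\chi\otimes V_{i_1}\otimes\dots\otimes V_{i_r}$ for some character $\chi$ and some $r\ge1$.

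We work with reduced subschemes of one component of $\Gr$. We also restrict equivariance from $G_\O$ to the subgroup generated by $G$ and $[G,G]_\O$. This does not change the orbits, the simples or, by Lemma \ref{lem:mult}, the multiplicity spaces. For a character $\chi$, the integer $m=\la\chi,\nu\ra$ is constant on the component, and
\begin{equation}\label{eq:twist}
q^m\chi\otimes P_{\lambda,\mu}=P_{\lambda,\mu+\chi},\qquad \cQ^M_{\chi\otimes E}=\chi\otimes\cQ^{M+m}_E.
\end{equation}

Let $X^M$ be the locus where $M$ is admissible for all the $V_i$. Let $H=\prod_iGL_{k_i}$, where $k_i$ is the rank of $\cQ^M_{V_i}$. The bundles $q^{-M}\cQ^M_{V_i}$ with their endomorphisms $t$ define an equivariant map
\[
\psi:X^M\to\cN/H.
\]
It is smooth: $X^M$ is the open part of a vector bundle over $\cN/H$ on which given maps $V_i\to\C^{k_i}$ generate under $t$. As in \cite{FF}, the preimage of a nilpotent orbit is empty or a single orbit, and $\Gr_\nu$ corresponds to the Jordan type with parts $\nu_j+M$. By \eqref{eq:Qfiber}, degrees at $t^\nu$ correspond to degrees at $e=\psi(t^\nu)$. The map $G_\nu\to H_e$ is surjective, and $\ell=d_\nu-2a_e$ does not depend on $\nu$.

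It follows that $\psi^\dagger=q^{\ell/2}\psi^*[\ell/2]$ is exact and sends simples to simples or zero. It preserves weights and is injective on the simples it does not kill. If all $\lambda_j+M$ are positive, then $H_e$ is the centralizer of $\lambda$ in $\prod_iGL_{n_i}$. Hence, for $M\gg0$, a twist \eqref{eq:twist} of $P_{\lambda,\mu}$ equals $\psi^\dagger P$ for a simple $P\in\Pc_\cN$ of weight zero.

\begin{Proposition}\label{prop:pure}
The rational functions $f^0_\nu(P_{\lambda,\mu})$ are invariant under $q\mapsto q^{-1}$. For dominant $\nu\ne\lambda$, the complex $R\Gamma(W_\nu,P_{\lambda,\mu}|_{W_\nu})$ lies in degrees $>d_\nu/2$. In particular $f^0_\nu(P_{\lambda,\mu})\equiv\delta_{\lambda\nu}s_\mu\pmod q$.
\end{Proposition}

\begin{proof}
We may assume that $P_{\lambda,\mu}=\psi^\dagger P$ and $\nu\le\lambda$. The derived fiber of $\psi^*P$ at $t^\nu$ is $P_e$. So the bound on degrees follows from Proposition \ref{prop:weights}(c) and \S\ref{sec:slices}.

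By \eqref{eq:fiber}, and because $\cN$ is a complete intersection in $\h$, the characters $f^0_\nu(\psi^\dagger P)$ and $\iota_e(P)$ differ by a nonzero factor independent of $P$. Let $P'$ be the simple of weight zero attached to $O_e$ and the trivial representation of $H_e$. Then $f^0_\nu(\psi^\dagger P')=1$, so $f^0_\nu(\psi^\dagger P)=\iota_e(P)/\iota_e(P')$. This ratio is invariant by Lemma \ref{lem:dual}.
\end{proof}

\subsection{The Lefschetz property}

\begin{Theorem}\label{thm:lefschetz}
Let $X$ be a Schubert variety and let $P,S\in\Pc_X$ be simple of weight zero. Let $E_1,\dots,E_k$ be any representations of $G$, and let $M_a$ be admissible for $E_a$ on $X$. Then
\[
\Phi_S\bigl(\cQ^{M_1}_{E_1}\otimes\dots\otimes\cQ^{M_k}_{E_k}\otimes P\bigr),
\]
with the operators $t_1,\dots,t_k$ induced by $t$ on the factors, is polarizable with center $\sum_aM_a$.
\end{Theorem}

\begin{proof}
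If a map of bundles has constant rank, then forming its image commutes with $\Phi_S(-\otimes P)$. Suppose that $M-1$ is admissible for $E$. Then $t$ has constant rank on $\cQ^M_E$ and $\cQ^M_E/\ker t=\cQ^{M-1}_E$. By Theorem \ref{thm:hodge}(b), we may therefore replace the $M_a$ by any larger integers.

Step 1: standard representations. Take all $M_a$ equal to one large $M$. After a twist we may assume that $P$ comes from $\Pc_\cN$. The claim then follows from Proposition \ref{prop:polar} and Lemma \ref{lem:mult}, since $\cQ^M_{V_i}$ is $q^M$ times the pullback of a standard representation of $H$.

Step 2: tensor products. We show that the theorem for $(E,E',E_3,\dots)$ implies the theorem for $(E\otimes E',E_3,\dots)$. Let $L_0,L$ and $L_0',L'$ be the lattices for $E$ and $E'$. Choose $c\ge1$ with $t^cL\subset L_0\subset t^{-c}L$, and likewise for $L_0',L'$. Take $M\ge3c$ and put $r=M+c$. Both $\cQ=\cQ^M_E$ and $\cQ'=\cQ^M_{E'}$ are modules over $R=\C[t]/t^r$. Consider the operator
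\[
h=\sum_{i+j=r-1}t^i\otimes t^j\quad\text{on}\quad\cQ\otimes\cQ'.
\]

For bundles of free $R$-modules $F,F'$, the operator $h$ identifies $F\otimes_RF'$ with a subbundle of $F\otimes F'$, naturally in $F$ and $F'$. Now $\cQ$ is a quotient of the free module $L_0/t^rL_0$ and a subbundle of the free module $t^{-c}L/t^ML$. The same holds for $\cQ'$. So the image of $h$ on $\cQ\otimes\cQ'$ is the image of
\[
L_0\otimes_\O L_0'\longrightarrow t^{-2c}(L\otimes_\O L')\big/t^{M-c}(L\otimes_\O L').
\]
Since $M-c\ge2c$, the integer $M-c$ is admissible for $E\otimes E'$. Thus $h$ has constant rank, and
\[
(\cQ\otimes\cQ')/\ker h\cong q\,\cQ^{M-c}_{E\otimes E'},
\]
with $t\otimes1$ and $1\otimes t$ both acting as $t$. The factor $q$ appears because $E$, $E'$ and $E\otimes E'$ are each given loop weight one.

By Proposition \ref{prop:diagonal} the resulting multiplicity space is polarizable. The contribution of the first factor to its center is $2M-(r-1)-1=M-c$, as required. Finally, $M-c$ can be made arbitrarily large.

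Step 3: the general case. By \eqref{eq:twist} the statement is preserved when an $E_a$ is twisted by a character. It is also preserved by direct sums and direct summands in each $E_a$. Together with Steps 1 and 2, this covers all representations.
\end{proof}

\subsection{Koszul complexes}

Let $P$ be simple of weight zero, and let $\cQ=\cQ^M_{N^*}$ with $M\gg0$. Fix $k\ge1$ and put $Q=\cQ^{\otimes k}\otimes P$. For $J\subset[k]=\{1,\dots,k\}$ let $\theta_J=\prod_{a\in J}t_a^M$, acting on $Q$. We say that an object has positive (or negative) weights if all its composition factors do.

\begin{Corollary}\label{cor:koszul}\hfill
\begin{enumerate}
\item The coefficients of $[I^k(P)]$ in the basis $[P_{\lambda,\mu}]$ are characters of representations of $SL_2$. In particular they are invariant under $q\mapsto q^{-1}$.
\item The cohomology of the Koszul complex
\begin{equation}\label{eq:koszul}
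\Sym^k\cQ\otimes P\to\Sym^{k-1}\cQ\otimes I^1(P)\to\dots\to I^k(P)
\end{equation}
has positive weights.
\item The first of the following subquotients has positive weights, and the second has negative weights:
\[
\ker\theta_{[k]}\Big/\sum_a\ker\theta_{[k]\smallsetminus a},\qquad
q^{-2kM}\Bigl(\bigcap_a\im\theta_{[k]\smallsetminus a}\Big/\im\theta_{[k]}\Bigr).
\]
Here kernels and images are graded as subobjects of $Q$.
\end{enumerate}
\end{Corollary}

\begin{proof}
Let $S$ be simple of weight zero. By Theorem \ref{thm:lefschetz}, $U=\Phi_S(Q)$ is polarizable with center $kM$. By Theorem \ref{thm:hodge}(b), $U/\ker\theta_{[k]}$ is polarizable with center $0$. Its sign component under $\mathfrak S_k$ is $\Phi_S(I^k(P))$, and hard Lefschetz for $t_1+\dots+t_k$ restricts to this component. This gives (a).

Form the complex $C$ with $C^j=\bigoplus_{|J|=j}(Q/\ker\theta_J)\otimes\det\C^J$, whose differential is the alternating sum of the projections. By Lemma \ref{lem:powers}, $\Phi_S(C)$ is exact in degrees $\le0$ for every $S$. So the cohomology of $C$ has positive weights. Taking $\mathfrak S_k$-invariants gives \eqref{eq:koszul} and proves (b).

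The complex $C$ is a quotient of the acyclic complex with $Q$ in place of each $Q/\ker\theta_J$. The long exact sequence identifies $H^{k-1}(C)$ with the first object in (c). Under a polarization of $U$, the subspaces $\ker\theta_J$ and $\im\theta_J$ are each other's orthogonals, and degree $j$ pairs with degree $2kM-j$. So the multiplicity spaces of the two objects in (c) are dual as graded vector spaces.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{The canonical basis}\label{sec:basis}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $P=P_{\lambda,\mu}$ and $b=[\sP_{\lambda,\mu}]$. By Proposition \ref{prop:image} we have $\kappa(b)=\sum_ku^k[I^k(P)]$. By Corollary \ref{cor:koszul}(a) and Proposition \ref{prop:pure}, the function $f^0_\nu(\kappa(b))$ is invariant under $q\mapsto q^{-1}$. So is $\Lambda_u(S_\nu)$. Hence $\overline b=b$ by \eqref{eq:fN}.

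For the congruence we may assume that $\nu\le\lambda$. By Proposition \ref{prop:pure}, $f^0_\nu$ vanishes modulo $q$ on objects with positive weights. Apply $f^0_\nu$ to the Euler characteristic of \eqref{eq:koszul}, multiply by $(-u)^k$, and sum over $k\ge0$. Since $\sum_i(-u)^i\ch\Sym^iV=\Lambda_u(V)^{-1}$, Corollary \ref{cor:koszul}(b) gives
\begin{equation}\label{eq:congruence}
f^0_\nu(\kappa(b))\big/\Lambda_u(\cQ_{t^\nu})\equiv f^0_\nu(P)\equiv\delta_{\lambda\nu}s_\mu\pmod q
\end{equation}
for each coefficient of these power series in $u$.

The kernel of $\cQ_{t^\nu}\to S_\nu$ is spanned by the vectors \eqref{eq:Qfiber} with $j\ge\max(0,\la\chi,\nu\ra)$. These have degree at least $1+|\la\chi,\nu\ra|$. Hence $\Lambda_u(\cQ_{t^\nu})/\Lambda_u(S_\nu)\equiv1\pmod q$. Multiplying \eqref{eq:congruence} by this ratio and using \eqref{eq:fN} proves \eqref{eq:main}.

For uniqueness, suppose that $a\ne0$ is the difference of two solutions. Expand $a$ in the basis $[\sP_{\nu,\mu'}]$, and let $\nu$ be maximal among the coweights which occur. Then $f_\nu(a)$ is a nonzero Laurent polynomial in $q$. It is invariant under $q\mapsto q^{-1}$ and contains only positive powers of $q$, which is impossible.
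\end{proof}

\begin{Remark}\label{rem:algorithm}
The basis can be computed without reference to $\cR$. First let $N=0$. Start with any class satisfying \eqref{eq:triangular}, and correct its coefficients by descending induction on $\nu$. At each step the correction to $f^0_\nu$ is a Laurent polynomial $c(q)$. The congruence determines its terms of degree $\le0$, and bar invariance determines $c(q)-c(q^{-1})$. For general $N$, Corollary \ref{cor:koszul} shows that $[I^k(P)]$ is the unique bar invariant class congruent to
\[
\sum_{i=1}^k(-1)^{i-1}[\Sym^i\cQ\otimes I^{k-i}(P)]
\]
modulo the span of the simples of positive weight.
\end{Remark}

\subsection{The Schur index}\label{sec:schur}

Let $*$ be the involution which dualizes characters of $G_\nu$, inverts $u$ and fixes $q$. Let $\mathfrak u_\nu$ be the nilradical of the stabilizer of $t^\nu$, let $\mathfrak w_\nu$ be the cotangent space of $W_\nu$ at $t^\nu$, and let $E_\nu=N^*_\O\cap t^\nu N^*_\O$. For $a,b\in A_{G,N}$ put
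\begin{equation}\label{eq:schur}
(a,b)=\sum_{\nu\text{ dominant}}\bigl[f_\nu(a)^*f_\nu(b)\,m_\nu\bigr]^{G_\nu},\qquad
m_\nu=\frac{\Lambda_{-1}(\mathfrak u_\nu)\,\Lambda_{-1}(\mathfrak w_\nu)}{\Lambda_u(E_\nu)\,\Lambda_u(E_\nu)^*}.
\end{equation}
Here $[-]^{G_\nu}$ is the multiplicity of the trivial character. This expresses the Schur index with two line defects as a sum over magnetic charges, cf. \cite{CGS,Ga}, and we take it as the definition. The three spaces in $m_\nu$ have positive degrees, so $m_\nu\equiv1\pmod q$. By Lemma \ref{lem:bar}(a) the pairing takes values in $\Z[u^{\pm1}](\!(q)\!)$.

\begin{proof}[Proof of Corollary \ref{cor:schur}]
The first claim follows from \eqref{eq:main} and the orthogonality of characters. Let $b=\sum c_{\lambda,\mu}(q,u)[\sP_{\lambda,\mu}]$ be nonzero and bar invariant. Its coefficients are symmetric in $q$, so the lowest power which occurs in them is $q^{-n}$ with $n\ge0$. The coefficient of $q^{-2n}u^0$ in $(b,b)$ is the sum of the squares of the coefficients of all monomials $q^{-n}u^j$ in all the $c_{\lambda,\mu}$. If $(b,b)\equiv1$, then $n=0$ and exactly one such coefficient is nonzero, with value $\pm1$.
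\end{proof}

\subsection{The weight filtration}\label{sec:mixed}

\begin{Lemma}\label{lem:mixed0}
Let $X\subset\Gr$ be a closed invariant subscheme of finite type, possibly nonreduced. If $0\to P'\to F\to P\to0$ is a nonsplit extension of simples in $\Pc_X$, then $\wt P'>\wt P$.
\end{Lemma}

\begin{proof}
Let $P$ and $P'$ have supports $\overline{\Gr}_\lambda$ and $\overline{\Gr}_\nu$. The canonical bundle of $\Gr_\nu$ has degree $d_\nu$ at $t^\nu$, so Serre duality negates weights. We may therefore assume that $\lambda\not<\nu$. Suppose that $\wt P'\le\wt P=0$. The sheaf $F$ is the intermediate extension of its restriction to the complement of $\overline{\Gr}_\nu\smallsetminus\Gr_\nu$. So it suffices to split the sequence there.

If $\lambda\neq\nu$, the extension class is a map from $P_{t^\nu}$ to a shift of a representation of degree $\le d_\nu/2$, in the derived category of the stabilizer. The source lies in degrees $>d_\nu/2$ by Proposition \ref{prop:pure}. Since the unipotent radical raises degrees, the map is zero.

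If $\lambda=\nu$, the restriction of $F$ to $W_\nu$ is, up to shift, an extension of a representation $\rho$ by a representation $\rho'$ with $\deg\rho'\le\deg\rho$. Functions of positive degree and the nilradical of the stabilizer must then act by zero. The sequence splits because $G_\nu\times\C^\times$ is reductive.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mixed}]
Let $0\to\sP'\to\sF\to\sP\to0$ be nonsplit. It comes from a nonsplit sequence on some $Y$. By Proposition \ref{prop:image} there are simples $P,P'\in\Pc_X$ such that $\sP=u^a\im(p^*P\to s_*P)$ and $\sP'=u^{a'}\im(p^*P'\to s_*P')$. They have the same weights as $\sP$ and $\sP'$. We may assume that $\min(a,a')=0$.

We use two natural transformations
\[
\cQ\otimes\kappa_{k-1}\xrightarrow{\ \mathrm{act}\ }\kappa_k\xrightarrow{\ \mathrm{coact}\ }q^{-2M}\cQ\otimes\kappa_{k-1}.
\]
The first is multiplication by the odd generators of $\O_Y$, and on $p^*P$ it is the exterior product. The second comes from the unit $\mathrm{id}\to\sigma_*\sigma^*$, and on $s_*P'$ it is the exterior coproduct.

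Case 1: $a=a'=0$. Then $\kappa_0(\sF)$ is an extension of $P$ by $P'$. By \eqref{eq:adj}, a splitting of it would give a nonzero map $p^*P\to\sF$ whose image does not contain $\sP'$. That image would split $\sF$. So $\kappa_0(\sF)$ is nonsplit, and Lemma \ref{lem:mixed0} applies.

Case 2: $a=0$ and $a'=k>0$. Normalize so that $\wt P=0$. The map $p^*P\to\sF$ given by \eqref{eq:adj} is surjective, because the sequence does not split. So $\mathscr K=\ker(p^*P\to\sP)$ surjects onto $\sP'$. The induced surjection $\kappa_k(\mathscr K)\to P'$ kills the image of $\mathrm{act}$, since $\kappa_{k-1}(\sP')=0$. The cokernel of $\mathrm{act}$ in $\kappa_k(\mathscr K)$ is the sign component of the first object in Corollary \ref{cor:koszul}(c). Hence $\wt P'>0$.

Case 3: $a'=0$ and $a=k>0$. Normalize so that $\wt P'=0$. Now $\sF\to s_*P'$ is injective, so $\sP$ embeds in $\mathscr C=s_*P'/\sP'$. The subobject $P\subset\kappa_k(\mathscr C)$ is killed by $\mathrm{coact}$, since $\kappa_{k-1}(\sP)=0$. The kernel of $\mathrm{coact}$ on $\kappa_k(\mathscr C)$ is the sign component of the second object in Corollary \ref{cor:koszul}(c), formed with $P'$. Hence $\wt P<0$.

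The existence of the filtration is a formal consequence \cite[\S4.1]{BGS}.
\end{proof}

Recall that a simple object is real if its convolution square is simple. The following is the graded form of Leclerc's conjecture for $\KP$. For symmetric quiver Hecke algebras it was proved in \cite{KKKO}.

\begin{Corollary}
Let $\sP,\sP'\in\KP$ be simple, with one of them real. Then the head of $\sP*\sP'$ is its only composition factor of lowest weight, and the socle is its only composition factor of highest weight.
\end{Corollary}

\begin{proof}
The head and the socle are simple by \cite[Cor.~1.4]{CW2}. By Theorem \ref{thm:mixed}, the layer of lowest weight is a semisimple quotient and the layer of highest weight is a semisimple subobject.
\end{proof}

\appendix

\section{Lefschetz modules}\label{app}

\subsection{Polarizable modules}

Let $U$ be a finite dimensional graded module over $\R[x_1,\dots,x_m]$, with each $x_a$ of degree two. We call $\ell=\sum_ac_ax_a$ \emph{positive} if all $c_a>0$. Suppose that $U$ lies in degrees $c-n,c-n+2,\dots,c+n$. A \emph{polarization} with center $c$ and dimension $n$ is a symmetric bilinear form which pairs $U_{c-j}$ only with $U_{c+j}$, makes each $x_a$ self-adjoint, and satisfies the following for all positive $\ell$ and all $j\ge0$.
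\begin{itemize}[leftmargin=12mm]
\item[(HL)] The map $\ell^j:U_{c-j}\to U_{c+j}$ is bijective.
\item[(HR)] If $v\in U_{c-j}$ is nonzero and primitive, meaning $\ell^{j+1}v=0$, then $(-1)^{(n-j)/2}\la v,\ell^jv\ra>0$.
\end{itemize}
A module is \emph{polarizable with center $c$} if its even and odd parts have polarizations with center $c$. A complex module is polarizable if the underlying real module is. A direct summand of a polarizable module is polarizable, by restriction of the form.

Up to signs, these are the polarized Hodge--Lefschetz modules of Hodge--Tate type in \cite{Ca}. Each one defines a nilpotent orbit with monodromy logarithms $x_a$. Any polarized Hodge--Lefschetz module is polarizable in our sense, as one sees by twisting its form by the Weil operator. We use three known results.

\begin{Theorem}\label{thm:hodge}\hfill
\begin{enumerate}
\item \textup{(Schmid, Cattani--Kaplan; see \cite[Thm.~3.1]{Ca}.)} Let $x_1,\dots,x_m$ be the monodromy logarithms of a polarizable real variation of Hodge structure with unipotent monodromy on a product of punctured discs. The associated graded of a fiber, for the monodromy filtration of $\sum_ax_a$, is polarizable with center $0$.
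\item \textup{(Descent; \cite[(1.16)]{CKS}, \cite[Thm.~3.2]{Ca}.)} Let $U$ be polarized with center $c$ and dimension $n$, and let $y=\sum_ac_ax_a$ with all $c_a\ge0$. Then $\la v,yw\ra$ polarizes $U/\ker y$, with center $c-1$ and dimension $n-1$.
\item \textup{(Purity; \cite[(1.13)]{CKS}, \cite{KK}.)} Let $U$ be polarizable with center $c$. Consider the complex with $j$th term $\bigoplus_{|J|=j}U/\ker\prod_{a\in J}x_a$, whose differential is the alternating sum of the projections. Its $j$th cohomology lies in degrees $\ge c-j$.
\end{enumerate}
\end{Theorem}

\begin{Lemma}\label{lem:powers}
Let $U$ be polarizable with center $c$, and let $M_1,\dots,M_m\ge1$ with $m\ge1$. The complex $C(U;M_1,\dots,M_m)$ with $j$th term $\bigoplus_{|J|=j}U/\ker\prod_{a\in J}x_a^{M_a}$ is exact in degrees $\le c-\sum_aM_a$.
\end{Lemma}

\begin{proof}
If all $M_a=1$ this follows from Theorem \ref{thm:hodge}(c), because the last differential is surjective. Otherwise say $M_m>1$, and let $C'$ denote the same construction in the first $m-1$ variables. Our complex is the fiber of the composition
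\[
C'(U)\to C'(U/\ker x_m)\to C'(U/\ker x_m^{M_m}).
\]
By the octahedral axiom it is an extension of $C(U/\ker x_m;M_1,\dots,M_m-1)$ by $C(U;M_1,\dots,M_{m-1},1)$. The claim follows from Theorem \ref{thm:hodge}(b) and induction on $\sum_aM_a$.
\end{proof}

\subsection{Descent to the diagonal}

The operator $h$ below is the class of the diagonal in $\mathbb P^{r-1}\times\mathbb P^{r-1}$. For $r\geq 2$ it is in general not a product of nonnegative linear forms, so Theorem \ref{thm:hodge}(b) does not apply to it directly. As in the classical join construction, we make it such a product on a $\mathbb P^1$-bundle. The induction in the proof follows the method of McMullen \cite{Mc}.

\begin{Proposition}\label{prop:diagonal}
Let $U$ be polarizable with center $c$, and suppose that $x_1^r=x_2^r=0$ on $U$. Put $h=\sum_{i+j=r-1}x_1^ix_2^j$. Then $x_1=x_2$ on $U/\ker h$, and this module is polarizable with center $c-r+1$.
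\end{Proposition}

\begin{proof}
We may assume that $U$ is polarized, of dimension $n$. Let
\[
\widetilde U=U[z]/(z-x_1)(z-x_2)=U\oplus zU,
\]
with $z$ of degree two. Give it the symmetric form defined for $v,w\in U$ by
\[
\la v,w\ra^\sim=0,\qquad \la v,zw\ra^\sim=\la v,w\ra,\qquad \la zv,zw\ra^\sim=\la v,(x_1+x_2)w\ra.
\]
Then $z$ and the $x_a$ are self-adjoint. Write $\xi(x_i)\in U$ for the value of $\xi\in\widetilde U$ at $z=x_i$. We have $\la\xi,(z-x_2)\eta\ra^\sim=\la\xi(x_1),\eta(x_1)\ra$, and the same with $1$ and $2$ exchanged.

We claim that this form polarizes $\widetilde U$ in the variables $z,x_1,\dots,x_m$, with center $c+1$ and dimension $n+1$. We use induction on $n$, starting from the zero module. A positive element can be written as
\[
L=\ell+az=\tfrac a2(z-x_1)+\tfrac a2(z-x_2)+\ell',\qquad \ell'=\ell+\tfrac a2(x_1+x_2),
\]
with $\ell$ positive and $a>0$. Suppose that $\xi\in\widetilde U_{c+1-j}$ with $j\ge1$, and that $L^j\xi=0$. Then
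\[
0=\la\xi,L^j\xi\ra^\sim=\frac a2\sum_{i=1,2}\bigl\la\xi(x_i),(\ell+ax_i)^{j-1}\xi(x_i)\bigr\ra+\la\xi,\ell'L^{j-1}\xi\ra^\sim.
\]
The vectors $\xi(x_i)$ are primitive in $U$ for $\ell+ax_i$. The image of $\xi$ is primitive in $\widetilde U/\ker\ell'=(U/\ker\ell')^\sim$, which is polarized by descent and induction. All three modules have center $c$ and dimension $n$, so the three terms have the same sign. Hence $\xi(x_1)=0$ and $\ell'\xi=0$. Write $\xi=v+zw$. Then $\ell'w=0$ and $w$ has degree less than $c$, so $w=0$. Thus $v=\xi(x_1)=0$. Since the graded dimension of $\widetilde U$ is symmetric, (HL) holds.

The positive elements form a connected set, so it is enough to check (HR) for one of them. Put $z'=az$ and divide the form by $a$. This turns $(\widetilde U,L)$ into the same construction for the pair $ax_1,ax_2$, with the operator $\ell+z'$. At $a=0$ we obtain the tensor product $U\otimes\R[z']/(z')^2$, which satisfies (HL) and (HR). These are open conditions, so they hold for small $a>0$. This proves the claim.

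Finally, on $\widetilde U$ we have $(z-x_1)z=(z-x_1)x_2$, and therefore
\[
z^r=z^r-x_1^r=(z-x_1)\sum_{i+j=r-1}x_1^iz^j=(z-x_1)h.
\]
Thus $z^r\xi=(z-x_1)h\,\xi(x_2)$. Evaluation at $z=x_2$ identifies $\widetilde U/\ker z^r$ with $U/\ker h$. On this module $z=x_2=x_1$, because $(x_1-x_2)h=0$. Applying descent $r$ times to $z$ completes the proof.
\end{proof}

\subsection{Multiplicity spaces}

Let $\mathcal C$ be a $\C$-linear abelian category of finite length with finite dimensional Hom spaces. Let $q$ be an autoequivalence which acts freely on the isomorphism classes of simples. For a simple $S$, let $I_S$ be its injective hull in the ind-completion of $\mathcal C$, and put
\[
\Phi_S(Q)=\bigoplus_k\Hom(Q,q^kI_S)^*,
\]
with the $k$th summand in degree $k$. This is an exact functor to graded vector spaces, and $\dim\Phi_S(Q)_k=[Q:q^kS]$. A morphism $q^2Q\to Q$ acts on $\Phi_S(Q)$ with degree two.

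\begin{Lemma}\label{lem:mult}
Let $\Phi$ be an exact $\C$-linear functor from $\mathcal C$ to finite dimensional graded vector spaces which commutes with $q$. If $\Phi$ and $\Phi_S$ have the same graded dimension on every simple object, then $\Phi\cong\Phi_S$.
\end{Lemma}

\begin{proof}
The functor $Q\mapsto\Phi(Q)_0^*$ is exact, so it is represented by an injective ind-object. That object is the injective hull of its socle, and the hypothesis says that the socle is $S$. The other degrees are obtained by applying powers of $q$.
\end{proof}

In particular, let $F$ be an exact functor which commutes with $q$, sends simples to simples or zero, and is injective on the simples it does not kill. Then $\Phi_{F(S)}\circ F\cong\Phi_S$ whenever $F(S)\ne0$.

\end{document}
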